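\documentclass[a4paper,11pt,oneside]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheoremstyle{named}{}{}{\itshape}{}{\bfseries}{.}{ }{#1 \thmnote{#3}}
\theoremstyle{named}
\newtheorem*{namedtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HF}{\widehat{HF}}
\newcommand{\HFK}{\widehat{HFK}}
\newcommand{\Spinc}{\mathrm{Spin}^c}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\fs}{\mathfrak{s}}
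\newcommand{\ft}{\mathfrak{t}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\tn}{\tau_{\mathbf{n}}}

\begin{document}
\title{Anosov flows, taut foliations and fibered hyperbolic $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for every $g\geq 2$ there are infinitely many closed hyperbolic $3$-manifolds that fiber over the circle with fiber of genus $g$ and support no Anosov flow. The obstruction is that neither these manifolds nor their double covers support a coorientable taut foliation with vanishing Euler class.

The same conclusions hold along infinite towers of cyclic covers. We also produce, for every $D$, fibered hyperbolic $3$-manifolds such that no cover of degree at most $D$ supports an Anosov flow.
\end{abstract}

\section{Introduction}

This paper is about closed hyperbolic $3$-manifolds that fiber over the circle. Our aim is to answer the next question.

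\begin{question}\label{question}
Let $M$ be a closed orientable hyperbolic $3$-manifold that fibers over the circle.
\begin{enumerate}[label=\arabic*)]
\item Must $M$ support a coorientable taut foliation with vanishing Euler class?
\item Must $M$ support an Anosov flow?
\end{enumerate}
\end{question}

The two parts are related, because the weak stable foliation of an Anosov flow is taut and, when coorientable, has trivial tangent bundle. The fibration answers neither of them: its Euler class is non-zero on the fiber, and the pseudo-Anosov suspension flow has singular orbits.

Part $2)$ belongs to the old problem of deciding which $3$-manifolds carry Anosov flows; see Potrie's survey \cite{Pot}. The classical obstruction of Margulis and Plante--Thurston \cite{PT}, exponential growth of the fundamental group, says nothing in the hyperbolic case. Goodman \cite{Goo} found the first hyperbolic manifolds with Anosov flows, and B\'eguin, Bonatti, Ma and Yu \cite{BBMY} have constructed large families of fibered ones. Hyperbolic manifolds without Anosov flows were found by Roberts--Shareshian--Stein \cite{RSS} and Calegari--Dunfield \cite{CD}. These are rational homology spheres with no taut foliations at all, so the obstruction cannot apply to a fibered manifold.

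Part $1)$ is a case of Yazdi's question \cite{Yaz} of which manifolds with positive first Betti number have a taut foliation with trivial Euler class. Classes of dual Thurston norm one that are not Euler classes of taut foliations were found in \cite{Yaz,GY}, and by Liu \cite{Liu} through the Floer homology of mapping tori. For the zero class, the closest work is that of Boyer, Gordon, Hu and McCoy \cite{BGHM}. They use Heegaard Floer homology to find hyperbolic rational homology spheres that have coorientable taut foliations, but none with vanishing Euler class.

We are not aware of an earlier example of a closed hyperbolic $3$-manifold with positive first Betti number and no Anosov flow. We show that both parts of Question \ref{question} have a negative answer, in every genus.

\begin{theorem}\label{main}
For every $g\geq 2$ there are infinitely many closed orientable hyperbolic $3$-manifolds $M$ that fiber over the circle with fiber of genus $g$ and such that
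\begin{itemize}
\item $M$ supports no coorientable taut foliation whose Euler class vanishes in $H^2(M;\Z)$;
\item $M$ supports no Anosov flow.
\end{itemize}
Both properties also hold for the $k$-fold cyclic cover of $M$ dual to the fiber, for every $k$ coprime to $15$.
\end{theorem}

We make no orientability assumption on the invariant foliations of the flow. An explicit family in genus two is given in Example \ref{example}.

It has also been asked whether every closed hyperbolic $3$-manifold has a finite cover with an Anosov flow \cite{Pot}. The degree of such a cover cannot be bounded, even among fibered manifolds.

\begin{theorem}\label{covers}
For every $D\geq 1$ there are infinitely many closed orientable hyperbolic $3$-manifolds $M$ that fiber over the circle and such that no cover of $M$ of degree at most $D$ supports an Anosov flow, or a coorientable taut foliation with vanishing Euler class.
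\end{theorem}

Both theorems come from a more general statement on monodromies containing high powers of Dehn twists. Let $S$ be a compact oriented surface of genus $g\geq 2$ with connected boundary, and set $V=H_1(S;\Z)$. A \emph{quadratic form} is a map $q:V\to\Z/2$ with $q(u+v)=q(u)+q(v)+u\cdot v$. A \emph{cut system} is a family of $g$ disjoint oriented simple closed curves with connected complement. We write $\tau_c$ for the Dehn twist along $c$, and $M_f$ for the closed mapping torus obtained from a diffeomorphism $f$ of $S$ after capping $\partial S$ with a disc.

\begin{theorem}\label{general}
Let $\varphi$ be a diffeomorphism of $S$ that preserves a quadratic form $q$, and let $c_1,\dots,c_g$ be a cut system with
$$
q(c_1)=\dots=q(c_g)=0\qquad\text{and}\qquad \det(\varphi_*c_i\cdot c_j)\neq 0 .
$$
Then there is a number $N$ with the following property. Let
$$
h=\varphi\,\tau_{c_1}^{n_1}\cdots\tau_{c_g}^{n_g},\qquad n_i\text{ even},\quad |n_i|\geq N,
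$$
and let $k\geq 1$ be such that $\varphi_*^k-1$ is invertible modulo $2$. Then $M_{h^k}$ supports neither a coorientable taut foliation with vanishing Euler class nor an Anosov flow.
\end{theorem}

The proof has a parallel in Santoro's study of surgeries on the Whitehead link \cite[Section 4]{San}, which adapts an argument of Hu \cite{Hu}. Santoro builds foliations from a fiber and the product discs swept out by arcs under the monodromy. He then shows that their Euler class vanishes after Dehn filling exactly when certain relative Euler numbers satisfy one congruence for each filling torus. Thurston's inequality keeps those numbers small, while the moduli can be large.

The manifold $M_h$ is a Dehn surgery on the curves $c_i$, and we compare congruences with bounds in the same way. The difference is that we must treat all taut foliations, and not only those transverse to the cores of the surgeries. We therefore use the fiber and the product discs to build a Heegaard diagram, and work with its generators instead of with foliations. The condition $q(c_i)=0$ turns the vanishing of the Euler class into the requirement that a generator wind about $n_i/2$ times around $c_i$, modulo $n_i$, for every $i$. The relevant generators have at most $g-1$ coordinates that can wind, and there are $g$ curves.

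\begin{remark}
All our examples have first Betti number one and non-trivial torsion in homology. We do not exclude taut foliations whose Euler class is a non-zero torsion element. Nor do we decide whether every hyperbolic $3$-manifold is finitely covered by one with an Anosov flow: some power of $h$ is the identity modulo $2$, and Theorem \ref{general} does not apply to it.
\end{remark}

\textbf{Structure of the paper.} Section \ref{sec floer} shows that a taut foliation with vanishing Euler class forces a certain knot Floer group to be non-zero. Section \ref{sec euler} proves the part of Theorem \ref{general} on foliations. There, Subsection \ref{sub background} collects some facts on winding numbers, Subsection \ref{sub generators} computes the Chern classes of the generators, and Subsection \ref{sub twists} deals with large twists. In Section \ref{sec anosov} we pass to Anosov flows and prove Theorems \ref{main} and \ref{covers}.

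\section{Floer homology}\label{sec floer}

The goal of this section is Proposition \ref{criterion}. We first fix some notation.

Diffeomorphisms of $S$ are always the identity near $\partial S$, and products are read from right to left. The closed surface obtained by capping $S$ is $\widehat S$. For a diffeomorphism $f$ of $S$ we let $Z_f$ be the closed manifold obtained from
$$
\frac{S\times[0,1]}{(x,1)\sim(f(x),0)}
$$
by collapsing the circle $\{x\}\times[0,1]$ to a point for each $x\in\partial S$. This is an open book with pages $S_t=S\times\{t\}$, and we call its binding $K$. The manifold $M_f$ is the $0$-surgery on $K$, and
$$
H_1(Z_f;\Z)=V/(f_*-1)V,\qquad H_1(M_f;\Z)\cong\Z\oplus H_1(Z_f;\Z).
$$

\begin{definition}
We call $f$ \textbf{nondegenerate mod $2$} if $f_*-1$ is invertible on $V/2V$.
\end{definition}

For the rest of the section $f$ is nondegenerate mod $2$. Then $H_1(Z_f;\Z)$ is finite of odd order, so $Z_f$ has a unique $\Spinc$ structure $\ft_0$ with $c_1(\ft_0)=0$. It is self-conjugate.

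A $\Spinc$ structure $\fs$ on $M_f$ is described by a pair $(\ft,j)$. Here $\ft\in\Spinc(Z_f)$ agrees with $\fs$ on the exterior of $K$, and $\langle c_1(\fs),[\widehat S]\rangle=2j$. Since $K$ is null-homologous, the restriction of $H^2(Z_f;\Z)$ to the exterior is an isomorphism. Hence the only $\Spinc$ structure on $M_f$ with vanishing first Chern class is $\fs_0=(\ft_0,0)$.

Floer homology is taken over $\F=\Z/2$. We write $\HF(M_f,\fs;\Lambda)$ for the Heegaard Floer homology with twisted coefficients in the field $\Lambda=\F(T)$, on which a generator of $H^1(M_f;\Z)\cong\Z$ acts as $T$.

Foliations are of class $C^{\infty,0}$, and \textbf{taut} means that a smooth closed transversal passes through every point. The other usual notions of tautness agree with this one up to isotopy \cite{CKR}. We need the following three results.

\begin{theorem}[\cite{ET,Bow,KR}]\label{ET}
Let $\mathcal F$ be a cooriented taut foliation on a closed oriented $3$-manifold $M\neq S^1\times S^2$. Then there are positive contact structures $\xi_+$ on $M$ and $\xi_-$ on $-M$ whose plane fields are $C^0$-close to $T\mathcal F$, and a symplectic form on $M\times[-1,1]$ that weakly fills $(M,\xi_+)\sqcup(-M,\xi_-)$.
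\end{theorem}

\begin{theorem}[{\cite[Theorem 4.2]{OSgenus}}]\label{OS}
Let $(Y,\xi)$ be a boundary component of a weak symplectic filling $(W,\omega)$, whose boundary may be disconnected. Then the contact invariant of $\xi$ is a non-torsion element of $\HF(-Y,\fs_\xi)$ with coefficients in the group ring of $\R$ twisted by $[\omega|_Y]$.
\end{theorem}

In \cite{OSgenus} this is proved over $\Z$, by mapping the invariant to an element of the group ring that has a coefficient $\pm1$. It therefore holds over $\F$ as well.

The third result is the surgery formula of \cite{OSint} for $0$-surgery, in its twisted form; see \cite{NiG,HL}. Let $C=CFK^\infty(Z_f,K,\ft)$, with its filtration by pairs $(i,j)$. Put
$$
\mathcal A=C\{\max(i,j)=0\},\qquad \mathcal B=C\{i=0\},
$$
and let $v:\mathcal A\to\mathcal B$ be the projection onto $C\{i=0,\,j\leq0\}$ followed by the inclusion.

\begin{theorem}\label{cone}
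There is a chain map $v':\mathcal A\to\mathcal B$ such that $\HF(M_f,(\ft,0);\Lambda)$ is isomorphic to the homology of the mapping cone of $v+Tv':\mathcal A\otimes\Lambda\to\mathcal B\otimes\Lambda$.
\end{theorem}

We denote by $\HFK(Z_f,K,\ft,A)$ the knot Floer homology in the $\Spinc$ structure $\ft$ and in Alexander grading $A$.

\begin{prop}\label{criterion}
Let $f$ be nondegenerate mod $2$, and suppose that $M_f$ supports a coorientable taut foliation with vanishing Euler class. Then there is $A>0$ such that $\HFK(Z_f,K,\ft_0,A)$ and $\HFK(Z_f,K,\ft_0,-A)$ are both non-zero.
\end{prop}

\begin{proof}
Let $\xi_\pm$ and the symplectic form $\omega$ be given by Theorem \ref{ET}. Nondegeneracy and the weak filling condition are both open. We may thus add to $\omega$ the pullback of a small closed $2$-form on $M_f$, and assume that $\omega$ has non-zero integral on $\widehat S$. The fraction field of $\F[\R]$, twisted by $[\omega]$, is then a field extension of $\Lambda$. Since $c_1(\xi_-)=0$, Theorem \ref{OS} applied to $(-M_f,\xi_-)$ gives
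\begin{equation}\label{nonzero}
\HF(M_f,\fs_0;\Lambda)\neq0.
\end{equation}

Assume that $\HFK(Z_f,K,\ft_0,A)=0$ for all $A>0$, and take $\ft=\ft_0$ in Theorem \ref{cone}. The kernel of $v$ is $C\{i<0,\,j=0\}$ and its cokernel is $C\{i=0,\,j>0\}$. Each has a finite filtration whose quotients are complexes $C\{(i,j)\}$ with $j-i>0$. The homology of such a quotient is $\HFK(Z_f,K,\ft_0,j-i)=0$. So $v$ is a quasi-isomorphism.

It follows that $\det(v_*+Tv'_*)$ is a polynomial in $T$ with non-zero constant term. Hence $v_*+Tv'_*$ is invertible over $\Lambda$ and the mapping cone is acyclic, which contradicts \eqref{nonzero}.

We have found $A>0$ with $\HFK(Z_f,K,\ft_0,A)\neq0$. As $\ft_0$ is self-conjugate, the symmetry of knot Floer homology \cite{OSknot} gives the same for $-A$.
\end{proof}

\section{Euler classes}\label{sec euler}

We now show that the groups of Proposition \ref{criterion} vanish for the monodromies of Theorem \ref{general}. The form $q$ and the cut system $c_1,\dots,c_g$, with $q(c_i)=0$, are fixed throughout the section. We also fix a Riemannian metric on $S$ and a norm $\|\cdot\|$ on $V\otimes\R$. The norm of the class of a $1$-cycle is at most a fixed multiple of its length.

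\subsection{Background}\label{sub background}

We choose the direction of Dehn twists so that $(\tau_c)_*u=u+(u\cdot c)c$. For a vector $\mathbf n=(n_1,\dots,n_g)$ of even integers we set $\tn=\tau_{c_1}^{n_1}\cdots\tau_{c_g}^{n_g}$. This map acts trivially on $V/2V$, and so it preserves $q$.

Let $\sigma$ be a nowhere vanishing vector field on $S$. An oriented simple closed curve $\gamma$ has a \textbf{winding number} $w(\gamma)$, which counts the turns of its tangent vector relative to $\sigma$. We use two classical facts:
\begin{itemize}
\item $w(\tau_c^n(\gamma))=w(\gamma)+n(\gamma\cdot c)w(c)$, see \cite{Chi};
\item there is a quadratic form whose value on every simple closed curve $\gamma$ is $w(\gamma)+1$ modulo $2$, and every quadratic form arises in this way from some $\sigma$, see \cite{Joh}.
\end{itemize}
We fix $\sigma$ inducing $q$. In particular each $w(c_i)$ is odd.

Given a diffeomorphism $f$, the angle from $\sigma$ to $f_*\sigma$ is a map from $S$ to the circle. Its degree along $\gamma$ is $w(\gamma)-w(f^{-1}(\gamma))$. Since the intersection form is unimodular, there is a unique $\chi(f)\in V$ with
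$$
\chi(f)\cdot\gamma=w(\gamma)-w(f^{-1}(\gamma))
$$
for all $\gamma$. This formula gives $\chi(ff')=\chi(f)+f_*\chi(f')$ and $\chi(\tau_c^n)=-n\,w(c)\,c$. It also shows that $\chi(f)\in2V$ when $f$ preserves $q$, and in that case we put $\psi(f)=\chi(f)/2$. Thus
\begin{equation}\label{psi}
\psi(ff')=\psi(f)+f_*\psi(f'),\qquad \psi(\tn)=\sum_{i=1}^g n_i\rho_i\,c_i,
\end{equation}
where
$$
\rho_i=-\frac{w(c_i)}{2}\in\Z+\frac12 .
$$

We need a second cocycle, which records how points move. Choose disjoint annuli $R_i\cong\R/\Z\times[0,1]$ around the curves $c_i$. We represent $\tau_{c_i}$ by the map $(\theta,t)\mapsto(\theta+\beta(t),t)$ of $R_i$, where $\beta$ is monotone from $0$ to $\pm1$. Fix $o\in\partial S$, and for each $y\in S$ choose a path $\ell_y$ from $o$ to $y$ as follows.
\begin{itemize}
\item If $y$ is not in the interior of any $R_i$, then $\ell_y$ avoids the interiors of all the annuli. This is possible because the curves form a cut system.
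\item If $y=(\theta,t)$ is in the interior of $R_i$, with $0\leq\theta<1$, then $\ell_y$ follows the path already chosen for $(0,0)\in R_i$, then the segment to $(\theta,0)$, then the segment to $(\theta,t)$.
\end{itemize}
We take the lengths of these paths to be uniformly bounded. For a diffeomorphism $f$ define
$$
E_f(y)=[f(\ell_y)-\ell_{f(y)}]\in V.
$$

\begin{lemma}\label{E}
The classes $E_f(y)$ have the following properties.
\begin{enumerate}
\item $E_{ff'}(y)=E_f(f'(y))+f_*E_{f'}(y)$.
\item For fixed $f$, the norm of $E_f(y)$ is bounded independently of $y$.
\item If $y$ lies in none of the annuli, then $E_{\tn}(y)=0$. If $y\in R_i$, then $E_{\tn}(y)=mc_i$ for an integer $m$ with $|m|\leq|n_i|$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first property follows by adding and subtracting $f(\ell_{f'(y)})$. The second holds because $f$ is Lipschitz. For the third, if $y$ is not in the interior of an annulus then $\tn$ fixes $\ell_y$ pointwise. If $y=(\theta,t)$ is in the interior of $R_i$, the two paths agree up to the point $(0,0)\in R_i$ and then stay in $R_i$. Their difference winds $\lfloor\theta+n_i\beta(t)\rfloor$ times around the annulus.
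\end{proof}

\subsection{Chern classes of generators}\label{sub generators}

We describe a doubly pointed Heegaard diagram for $(Z_f,K)$. It is a version of the diagram of Honda--Kazez--Mati\'c \cite{HKM}, adapted to the binding as in the work of Baldwin and Vela-Vick \cite{BV}.

Divide $\partial S$ into two intervals $I_a$ and $I_b$. Choose disjoint arcs $a_1,\dots,a_{2g}$, with endpoints in the interior of $I_a$, that cut $S$ into a disc. In this disc, join the midpoints of the $4g$ copies of the arcs to the interior of $I_b$ by disjoint segments. After regluing we get disjoint arcs $b_1,\dots,b_{2g}$ with endpoints in $I_b$. They also cut $S$ into a disc. The arc $b_i$ meets $a_i$ in one point $s_i$, and it misses the other $a_j$.

The surface $\Sigma=S_0\cup S_{1/2}$ splits $Z_f$ into two handlebodies. The product discs $a_i\times[0,\frac12]$ and $b_i\times[\frac12,1]$ are complete systems of meridian discs for them, with boundaries
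$$
\alpha_i=\bigl(a_i\times\{\tfrac12\}\bigr)\cup\bigl(a_i\times\{0\}\bigr),\qquad
\beta_i=\bigl(b_i\times\{\tfrac12\}\bigr)\cup\bigl(f(b_i)\times\{0\}\bigr).
$$
A $C^1$-small perturbation of the $a_i$ makes them transverse to the arcs $f(b_j)$, while keeping their lengths bounded independently of $f$. The interval $I_b$ misses the $\alpha$ curves and $I_a$ misses the $\beta$ curves. Therefore the two common endpoints of these intervals, used as basepoints, represent the knot $K$.

A generator $\x$ of the diagram has $2g$ coordinates. We write $d(\x)$ for the number of those in $S_0$; the others are among the points $s_i\in S_{1/2}$. The only generator with $d=0$ is $\x_0=(s_1,\dots,s_{2g})$. Let $\ft(\x)$ be the $\Spinc$ structure of $\x$ and $A(\x)$ its Alexander grading.

Recall that two generators $\x,\x'$ determine a cycle $\varepsilon(\x,\x')$, made of arcs from $\x$ to $\x'$ in the $\alpha$ curves and arcs from $\x'$ to $\x$ in the $\beta$ curves. Up to overall signs, its class in $H_1(Z_f;\Z)$ is dual to $\ft(\x)-\ft(\x')$, and its linking number with $K$ is $A(\x)-A(\x')$; see \cite{OSdisk,OSknot}.

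\begin{lemma}\label{diagram}
Suppose that $Z_f$ is a rational homology sphere. Then:
\begin{itemize}
\item $A(\x)=\pm(d(\x)-g)$, with the same sign for all $\x$;
\item the Poincar\'e dual of $c_1(\ft(\x_0))$ is the class of $\pm\chi(f)$ in $V/(f_*-1)V$.
\end{itemize}
\end{lemma}

\begin{proof}
Push the arcs of $\varepsilon(\x_0,\x)$ into the interiors of the product discs. The resulting cycle meets the page $S_{1/4}$ once for each coordinate of $\x$ in $S_0$, always with the same sign. So $A(\x)-A(\x_0)=\pm d(\x)$. Now $0\leq d(\x)\leq2g$, and the knot Floer homology of a fibered knot of genus $g$ is non-zero in both Alexander gradings $g$ and $-g$ \cite{OScontact}. This forces the first formula.

In particular, $\x_0$ generates one of the two extremal knot Floer groups. By \cite{OScontact}, these lie in the $\Spinc$ structure of the contact structure $\xi$ supported by the open book and in its conjugate. Hence $c_1(\ft(\x_0))=\pm c_1(\xi)$.

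Let $X$ be the exterior of $K$. Over $X$ the bundle $\xi$ is isomorphic to the tangent bundle of the pages. We define a section of the latter by taking $\sigma$ on $S_t$ for $t\in[\frac12,1]$, and a generic homotopy from $f_*\sigma$ to $\sigma$, constant near $\partial S$, for $t\in[0,\frac12]$. Its zero set is a cycle in $S\times[0,\frac12]$. Up to an overall sign, this cycle meets each annulus $\gamma\times[0,\frac12]$ algebraically $\chi(f)\cdot\gamma$ times, so its class is $\pm\chi(f)$. The second formula follows, because $H^2(Z_f;\Z)\to H^2(X;\Z)$ is an isomorphism.
\end{proof}

We can now turn the vanishing of the Euler class into a congruence.

\begin{prop}\label{congruence}
There is a constant $C_0$, independent of $f$, with the following property. Let $f$ preserve $q$ and be nondegenerate mod $2$, and suppose that $M_f$ supports a coorientable taut foliation with vanishing Euler class. Then there are points $y_1,\dots,y_d\in S$ with $0\leq d\leq g-1$, a sign $\eta=\pm1$, and a class $\delta\in V$ with $\|\delta\|\leq C_0$, such that
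\begin{equation}\label{cong}
\psi(f)+\eta\sum_{l=1}^dE_f(y_l)+\delta\ \in\ (f_*-1)V.
\end{equation}
\end{prop}

\begin{proof}
By Proposition \ref{criterion}, the diagram has generators in the $\Spinc$ structure $\ft_0$ with Alexander gradings of both signs. By Lemma \ref{diagram}, one of them, say $\x$, has $d=d(\x)\leq g-1$. Write its coordinates in $S_0$ as
$$
f(y_l)\in a_{i_l}\cap f(b_{j_l}),\qquad l=1,\dots,d.
$$
The remaining coordinates are points $s_i$, so the sets $\{i_l\}$ and $\{j_l\}$ are equal.

Let $P_l$ be the path in $a_{i_l}$ from $s_{i_l}$ to $f(y_l)$. Let $Q_l$ and $Q_l'$ be paths that run from $o$ along $\partial S$ to the same endpoint of $b_{j_l}$, and then along $b_{j_l}$ to $y_l$ and to $s_{j_l}$ respectively. All these paths can be taken of length bounded independently of $f$. When we project the handlebody $S\times[0,\frac12]$ to $S$, the cycle $\varepsilon(\x_0,\x)$ becomes $\sum_l(P_l+Q'_l-f(Q_l))$. Its class is
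$$
\Bigl[\sum_l\bigl(P_l+Q_l'-\ell_{f(y_l)}\bigr)\Bigr]-f_*\Bigl[\sum_l\bigl(Q_l-\ell_{y_l}\bigr)\Bigr]-\sum_lE_f(y_l).
$$
The two sums in brackets are cycles of bounded length, and $f_*$ acts as the identity on $V/(f_*-1)V$. In this quotient we therefore have
$$
[\varepsilon(\x_0,\x)]=\delta'-\sum_lE_f(y_l),
$$
where $\|\delta'\|$ is bounded independently of $f$.

The difference $c_1(\ft(\x))-c_1(\ft(\x_0))$ is dual to $\pm2[\varepsilon(\x_0,\x)]$, and $c_1(\ft(\x))=0$. By Lemma \ref{diagram} we get $2\psi(f)\pm2[\varepsilon(\x_0,\x)]=0$ in $V/(f_*-1)V$. This group has odd order, so we may divide by $2$, and \eqref{cong} follows.
\end{proof}

\subsection{The case of large twists}\label{sub twists}

It remains to see that \eqref{cong} has no solution when $f$ is a power of $\varphi\tn$ and the twists are large. It is important that the estimates below do not depend on the power.

\begin{prop}[First part of Theorem \ref{general}]\label{foliations}
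Let $\varphi$ preserve $q$ and satisfy $\det(\varphi_*c_i\cdot c_j)\neq0$. There is $N$ such that, if the $n_i$ are even with $|n_i|\geq N$ and $\varphi^k$ is nondegenerate mod $2$, then $M_{(\varphi\tn)^k}$ supports no coorientable taut foliation with vanishing Euler class.
\end{prop}

\begin{proof}
Put $h=\varphi\tn$ and $\nu=\min_i|n_i|$, which we assume positive. Since $h$ and $\varphi$ agree on $V/2V$, the map $f=h^k$ preserves $q$ and is nondegenerate mod $2$. Suppose that $M_f$ has a foliation as in the statement, and let $y_l$, $\eta$ and $\delta$ be given by Proposition \ref{congruence}. We will bound $\nu$ from above. The constants $C_1,C_2,\dots$ depend on $\varphi$ and on the choices fixed in this section, but not on $\mathbf n$, on $k$, or on the points $y_l$.

\medskip
\emph{Step 1: splitting the congruence into $k$ equations.} For $0\leq j\leq k-1$ let
$$
e_j=\psi(h)+\eta\sum_{l=1}^dE_h(h^j(y_l)).
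$$
The cocycle identities of \eqref{psi} and Lemma \ref{E} give
$$
\psi(f)+\eta\sum_lE_f(y_l)=\sum_{j=0}^{k-1}h_*^{\,k-1-j}e_j.
$$
So \eqref{cong} provides $u_0\in V$ with
$$
u_0=h_*^ku_0+\sum_{j=0}^{k-1}h_*^{\,k-1-j}e_j+\delta.
$$
Define $u_{j+1}=h_*u_j+e_j$ for $0\leq j\leq k-2$. Then $u_0=h_*u_{k-1}+e_{k-1}+\delta$. From now on the index of $u_j$ is read modulo $k$.

We apply the cocycle identities again, to the product $h=\varphi\tn$. The classes $\psi(\varphi)$, $E_\varphi(y)$ and $\delta$ are bounded, and $(\tn)_*u=u+\sum_in_i(u\cdot c_i)c_i$. We obtain, for $0\leq j\leq k-1$,
\begin{equation}\label{recursion}
u_{j+1}=\varphi_*\Bigl(u_j+\sum_{i=1}^gm_{ij}c_i\Bigr)+\delta_j,\qquad\|\delta_j\|\leq C_1,
\end{equation}
where
\begin{equation}\label{mij}
m_{ij}=n_i\,(u_j\cdot c_i+\rho_i)+\theta_{ij}
\end{equation}
and $\theta_{ij}$ is the coefficient of $c_i$ in $\eta\sum_lE_{\tn}(h^j(y_l))$. By Lemma \ref{E} we have $|\theta_{ij}|\leq g|n_i|$, and $\theta_{ij}=0$ if none of the points $h^j(y_l)$ lies in $R_i$. Set $m=\max_{i,j}|m_{ij}|$.

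\medskip
\emph{Step 2: a lower bound for $m$.} There are $g$ disjoint annuli and at most $g-1$ points $y_l$. Hence $\theta_{i0}=0$ for some $i$. As $u_0\cdot c_i$ is an integer and $\rho_i\in\Z+\frac12$, equation \eqref{mij} gives
\begin{equation}\label{lower}
m\geq|m_{i0}|\geq\frac{\nu}{2}.
\end{equation}

\medskip
\emph{Step 3: an upper bound for $m$.} Dividing \eqref{mij} by $n_i$ we get
$$
|u_j\cdot c_i|\leq\frac m\nu+C_2\qquad\text{for all } i,j.
$$
Let $v_j=u_j+\sum_im_{ij}c_i$. The curves $c_i$ are disjoint, so $v_j\cdot c_i=u_j\cdot c_i$. By \eqref{recursion} we also have $\varphi_*v_j\cdot c_i=(u_{j+1}-\delta_j)\cdot c_i$. Thus all the numbers $|v_j\cdot c_i|$ and $|\varphi_*v_j\cdot c_i|$ are at most $m/\nu+C_3$.

The linear map $V\otimes\R\to\R^{2g}$ sending $v$ to $(v\cdot c_i,\ \varphi_*v\cdot c_i)_i$ is injective. Indeed, a vector orthogonal to all the $c_i$ lies in their span, and on this span the remaining coordinates are injective because $\det(\varphi_*c_i\cdot c_j)\neq0$. It follows that
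$$
\|v_j\|\leq C_4\Bigl(\frac m\nu+1\Bigr),\qquad
\|u_{j+1}\|=\|\varphi_*v_j+\delta_j\|\leq C_5\Bigl(\frac m\nu+1\Bigr)
$$
for all $j$. Finally, $\sum_im_{ij}c_i=v_j-u_j$ and the $c_i$ are linearly independent, so
\begin{equation}\label{upper}
m\leq C_6\Bigl(\frac m\nu+1\Bigr).
\end{equation}

\medskip
If $\nu>4C_6$, then \eqref{upper} gives $m\leq\frac43C_6<\frac\nu3$, which is incompatible with \eqref{lower}. Any $N>4C_6$ therefore has the required property.
\end{proof}

\section{Anosov flows}\label{sec anosov}

In this section we complete the proof of Theorem \ref{general} and apply it to hyperbolic manifolds. Recall that a smooth flow with generator $X$ on a closed $3$-manifold $M$ is \textbf{Anosov} if there is a continuous invariant splitting into line bundles
$$
TM=\R X\oplus E^s\oplus E^u
$$
with $E^s$ uniformly contracted and $E^u$ uniformly expanded. The plane field $\R X\oplus E^s$ is tangent to the weak stable foliation. This foliation is of class $C^1$, with smooth leaves and no compact leaves, and so it is taut.

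\begin{proof}[Proof of Theorem \ref{general}]
Take $N$ from Proposition \ref{foliations}, which gives the statement on foliations. Let $f=h^k$, and suppose that $M_f$ supports an Anosov flow.

Since $f$ is nondegenerate mod $2$, we have $H^1(M_f;\Z/2)\cong\Z/2$. Its non-zero element corresponds to the double cover $M_{f^2}\to M_f$. Hence every line bundle on $M_f$ becomes trivial on $M_{f^2}$, and in particular $E^s$ and $E^u$ do. The weak stable foliation of the lifted flow is then a coorientable taut foliation with trivial tangent bundle.

On the other hand $\varphi_*^{2k}-1\equiv(\varphi_*^k-1)^2$ modulo $2$, so $\varphi^{2k}$ is nondegenerate mod $2$. Proposition \ref{foliations} says that $M_{f^2}=M_{h^{2k}}$ has no such foliation, a contradiction.
\end{proof}

By Thurston's theorem \cite{Thu}, $M_h$ is hyperbolic when $h$ is pseudo-Anosov on $\widehat S$. Before the general construction, we give an example that can be written down in full.

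\begin{ex}\label{example}
Let $g=2$, and view $\widehat S$ as the double cover of the sphere branched over the vertices of a hexagon. The preimages of the sides, in cyclic order, are simple closed curves $\gamma_1,\dots,\gamma_6$. Consecutive curves meet once, the other pairs are disjoint, and the complement of their union consists of four discs. We obtain $S$ by removing a small disc from one of these. Consider
$$
h=\varphi\,\tau_{\gamma_3}^{m}\tau_{\gamma_6}^{-n},\qquad
\varphi=\tau_{\gamma_1}\tau_{\gamma_2}^{-1}\tau_{\gamma_4}^{-1}\tau_{\gamma_5},\qquad m,n>0.
$$
The twists along the multicurves $\gamma_1\cup\gamma_3\cup\gamma_5$ and $\gamma_2\cup\gamma_4\cup\gamma_6$ appear with opposite signs, so $h$ is pseudo-Anosov on $\widehat S$ by Penner's construction \cite{Pen}.

With suitable orientations, $(x_1,y_1,x_2,y_2)=(\gamma_1,\gamma_2,\gamma_5,\gamma_4)$ is a symplectic basis of $V$ with $x_i\cdot y_i=1$. In this basis the cut system $c_1=\gamma_3$, $c_2=\gamma_6$ is given by $c_1=x_1+x_2$ and $c_2=y_1-y_2$. The quadratic form with $q(x_i)=q(y_i)=1$ is preserved by each factor of $\varphi$, and $q(c_1)=q(c_2)=0$. We compute
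$$
\varphi_*x_1=2x_1-y_1,\quad \varphi_*y_1=y_1-x_1,\quad \varphi_*x_2=x_2-y_2,\quad \varphi_*y_2=2y_2-x_2,
$$
and hence
$$
(\varphi_*c_i\cdot c_j)=\begin{pmatrix}2&1\\1&-2\end{pmatrix}.
$$
The characteristic polynomial of $\varphi_*$ is $(t^2+t+1)^2$ modulo $2$. By Theorem \ref{general}, if $m$ and $n$ are even and large enough, the hyperbolic manifold $M_{h^k}$ has no Anosov flow for any $k$ not divisible by $3$.
\end{ex}

For the general construction we use two results on pseudo-Anosov classes of $\widehat S$.
\begin{itemize}
\item If $f$ is pseudo-Anosov and $c$ is an essential simple closed curve, then $f\tau_c^n$ is pseudo-Anosov for all but finitely many $n$ (Fathi \cite{Fat}).
\item A random walk on the mapping class group whose support is a finite symmetric generating set is pseudo-Anosov with probability tending to one (Maher \cite{Mah}).
\end{itemize}
Let $\Mod(S)$ be the mapping class group of $S$ relative to the boundary. A lazy random walk on $\Mod(S)$ equidistributes in every finite quotient. So Maher's theorem implies that every coset of a finite index normal subgroup of $\Mod(S)$ contains a class that is pseudo-Anosov on $\widehat S$.

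\begin{prop}\label{cosets}
Let $\varphi_0\in\Mod(S)$ preserve a quadratic form $q$ with Arf invariant zero, and let $\Gamma$ be a finite index normal subgroup of $\Mod(S)$ that acts trivially on $V/2V$. Then the coset $\varphi_0\Gamma$ contains infinitely many classes $h$, with pairwise non-homeomorphic mapping tori, such that:
\begin{itemize}
\item $M_h$ is hyperbolic;
\item whenever $\varphi_0^k$ is nondegenerate mod $2$, the manifold $M_{h^k}$ supports neither an Anosov flow nor a coorientable taut foliation with vanishing Euler class.
\end{itemize}
\end{prop}

\begin{proof}
Since its Arf invariant is zero, $q$ vanishes on a Lagrangian subspace of $V/2V$. The group $\Mod(S)$ surjects onto $\mathrm{Sp}(2g,\Z/2)$, so there is a cut system $c_1,\dots,c_g$ with $q(c_i)=0$.

Let $e$ be twice the index of $\Gamma$, and let $p$ be a prime not dividing $e$. The group $\Gamma$ contains the $e$-th power of every Dehn twist. Its image in $\mathrm{Sp}(2g,\Z/p)$ thus contains the image of every Dehn twist, and is the whole group. So we can find $\varphi_1\in\varphi_0\Gamma$ such that $\det((\varphi_1)_*c_i\cdot c_j)$ is non-zero modulo $p$.

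Let $\Gamma'\subset\Gamma$ be the subgroup acting trivially on $V/pV$, and choose $\varphi\in\varphi_1\Gamma'$ that is pseudo-Anosov on $\widehat S$. Then $\varphi$ satisfies the hypotheses of Theorem \ref{general}, and it agrees with $\varphi_0$ on $V/2V$. Using Fathi's theorem $g$ times, we choose in turn arbitrarily large multiples $n_1,\dots,n_g$ of $e$ such that each $\varphi\tau_{c_1}^{n_1}\cdots\tau_{c_i}^{n_i}$ is pseudo-Anosov. The class $h=\varphi\tn$ lies in $\varphi_0\Gamma$, and it has the two required properties as soon as all $n_i\geq N$.

It remains to distinguish the manifolds. The determinant
$$
\det(h_*-1)=\det\bigl((\tn)_*-\varphi_*^{-1}\bigr)
$$
is a polynomial in $n_1,\dots,n_g$ of degree at most one in each variable. The coefficient of $n_1\cdots n_g$ is, up to sign, the determinant of the map induced by $1-\varphi_*^{-1}$ from $L=\langle c_1,\dots,c_g\rangle$ to $V/L$. This equals $\pm\det(\varphi_*c_i\cdot c_j)\neq0$. Therefore the order of the torsion of $H_1(M_h;\Z)$ tends to infinity with $\min_in_i$.
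\end{proof}

We take the classes $\varphi_0$ from fibered knots in $S^3$. The monodromy of such a knot preserves the quadratic form $q(u)=\mathrm{lk}(u,u^+)$ modulo $2$, and its characteristic polynomial is the Alexander polynomial $\Delta$. The Arf invariant of $q$ is zero if and only if $\Delta(-1)\equiv\pm1$ modulo $8$ \cite{Lev}.

\begin{proof}[Proof of Theorem \ref{main}]
If $g$ is even, take the connected sum of $g$ trefoils. If $g$ is odd, take the connected sum of $g-2$ trefoils and one torus knot $T(2,5)$. In both cases we get a fibered knot of genus $g$ with an even number of summands, each of Arf invariant one. Its monodromy $\varphi_0$ therefore preserves a form with Arf invariant zero.

The roots of $\Delta$ in an algebraic closure of $\Z/2$ have order $3$ or $5$. So $\varphi_0^k$ is nondegenerate mod $2$ for all $k$ coprime to $15$. The theorem now follows from Proposition \ref{cosets}, with $\Gamma$ the kernel of the action on $V/2V$.
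\end{proof}

\begin{namedtheorem}[\ref{covers}]
For every $D\geq 1$ there are infinitely many closed orientable hyperbolic $3$-manifolds $M$ that fiber over the circle and such that no cover of $M$ of degree at most $D$ supports an Anosov flow, or a coorientable taut foliation with vanishing Euler class.
\end{namedtheorem}

\begin{proof}
We may assume $D\geq2$. Fix distinct primes $p,p'>D$, and let $\varphi_0$ be the monodromy of the torus knot $T(p,p')$, with fiber $S$. Its Alexander polynomial is
$$
\Delta(t)=\frac{(t^{pp'}-1)(t-1)}{(t^p-1)(t^{p'}-1)}.
$$
We have $\Delta(-1)=1$, so $\varphi_0$ preserves a form with Arf invariant zero. Modulo $2$ the roots of $\Delta$ have order $pp'$, so $\varphi_0^k$ is nondegenerate mod $2$ for $1\leq k\leq D$.

Let $\Gamma$ be the kernel of the action of $\Mod(S)$ on the finite set of homomorphisms from $\pi_1(S,o)$ to the symmetric group $\mathfrak S_D$. Since $D\geq2$, it acts trivially on $V/2V$. Let $h\in\varphi_0\Gamma$ be one of the classes given by Proposition \ref{cosets}. It is enough to show that every connected cover of $M_h$ of degree $k\leq D$ is the cyclic cover $M_{h^k}$.

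Such a cover gives a homomorphism $\pi_1(M_h)\to\mathfrak S_D$. Let $\rho$ be the induced homomorphism on $\pi_1(S,o)$. Then $\rho\circ h_*$ is conjugate to $\rho$ in $\mathfrak S_D$, and $\rho\circ h_*=\rho\circ(\varphi_0)_*$ by the definition of $\Gamma$. Hence $\rho$ extends to the fundamental group of the mapping torus of $\varphi_0$ on $S$. This is the knot group
$$
G=\langle x,y\mid x^p=y^{p'}\rangle .
$$
The order of $\mathfrak S_D$ is coprime to $p$ and $p'$. The images of $x$ and $y$ are therefore powers of the image of $x^p=y^{p'}$, and the image of $G$ is cyclic. As $\pi_1(S,o)$ is the commutator subgroup of $G$, the homomorphism $\rho$ is trivial. So the cover is pulled back from a cover of the circle, as we wanted.
\end{proof}

We end with a consequence for diffeomorphisms. Fenley and Potrie \cite{FP} proved that a closed hyperbolic $3$-manifold with a partially hyperbolic diffeomorphism supports an Anosov flow. Together with our results, this gives the following.

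\begin{cor}
The manifolds and the covers in Theorems \ref{main} and \ref{covers} admit no partially hyperbolic diffeomorphism.\hfill$\square$
\end{cor}

\end{document}
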